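\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{array}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
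\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\OG}{\mathrm{OG}}

\begin{document}

\title[Hermitian symmetric spaces via rational curves]{Hermitian symmetric spaces via degrees of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise all irreducible compact Hermitian symmetric spaces by degrees of rational curves.
On a Fano manifold of dimension $n$, any $N$ points can be interpolated, at prescribed points of the domain, by a possibly reducible rational curve of anticanonical degree at most $Nn$.
In Picard number one, we prove that this bound is attained for some $N\ge 2$ if and only if the manifold is Hermitian symmetric.

The case $N=2$ is a maximal diameter theorem: any two points are joined by a chain of rational curves of degree less than $2n$, unless the manifold is Hermitian symmetric of tube type.
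We deduce results on Fano manifolds of large index and a case of the Campana--Peternell conjecture.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec : intro}

In this paper, we solve the problem of recognising the irreducible compact Hermitian symmetric spaces from the degrees of their rational curves.
The same argument determines the extremal manifolds of Picard number one in the rational connectedness theorem for Fano manifolds.

Numerical characterisations of two of these spaces are well known.
Let $X$ be a Fano manifold of dimension $n\ge 3$.
If every rational curve $C\subset X$ satisfies
\[
-K_X\cdot C\ge n+1,
\]
then $X\cong\PP^n$ by Cho--Miyaoka--Shepherd-Barron \cite{CMSB}.
If the least degree is $n$, then $X$ is a quadric by Miyaoka and Dedieu--H\"oring \cite{Miy, DH}.
This approach does not extend to the remaining spaces, since their least degrees are also those of smooth hypersurfaces.
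They are instead recognised from the projective geometry of their minimal rational tangents \cite{Mok, HH}, or from a supply of $\CC^\times$-actions \cite{Liu}.

We replace the least degree of a curve by the least degree needed to pass through several points.
By Campana and Koll\'ar--Miyaoka--Mori \cite{Cam, KMM}, any two points of a Fano manifold are joined by a chain of rational curves.
The classical estimates for its anticanonical degree are $n(n+1)$ in Picard number one, and exponential in $n$ in general (see \cite{Nad} and \cite[\S V.2]{Kol}).

\textbf{Spaces.}
Throughout, $X$ is a complex Fano manifold of dimension $n>0$, and the \emph{degree} of a curve means its degree with respect to $-K_X$.
An \emph{irreducible Hermitian symmetric space} is a quotient $G/P$ of a simple algebraic group by a proper parabolic subgroup with abelian unipotent radical.
It is \emph{of tube type} if $P$ is conjugate to an opposite parabolic.
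These spaces are listed in Table~\ref{tab : spaces}.

\textbf{Invariants.}
A \emph{comb} is a morphism $\PP^1\to X$ with finitely many trees of rational curves attached to it (see Definition~\ref{def : comb}).
The \emph{$N$-point degree} $d_N(X)$ is the least integer $e$ such that, for all distinct $p_1,\dots,p_N\in\PP^1$ and all $x_1,\dots,x_N\in X$, some comb of degree at most $e$ passes through $x_i$ over $p_i$ for every $i$.
In particular, $d_2(X)$ is the diameter of $X$, where the distance between two points is the least degree of a chain of rational curves joining them.

\textbf{Methods.}
We let the points $p_i$ collide and count dimensions in a space of polynomial maps.
This bounds $d_N(X)$.
When the bound is attained, it also produces an $n$-dimensional family of maps $\PP^1\to X$ that cannot break away from the $p_i$.
We show that the velocities of these maps are global vector fields, and then apply the residue theorem.

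\subsection{Main results}

Our main theorem characterises all the spaces of Table~\ref{tab : spaces} by a single equality.
It assumes nothing about automorphisms, projective embeddings or minimal rational tangents.

\begin{theorem}[Theorems~\ref{thm : bound} and \ref{thm : main}]\label{thm : intro main}
Every Fano manifold $X$ of dimension $n$ satisfies $d_N(X)\le Nn$ for all $N\ge 2$.
If $X$ has Picard number one, then the following are equivalent.
\begin{enumerate}
    \item $d_N(X)=Nn$ for some $N\ge 2$.
    \item $X$ is an irreducible Hermitian symmetric space.
\end{enumerate}
\end{theorem}

\begin{table}[h]
\centering
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}
\hline
\textbf{Space} & \textbf{Dimension} & \textbf{Index} & \textbf{An $N$ with $d_N=Nn$} & \textbf{Tube type}\\
\hline\hline
$\Gr(a,m)$ & $a(m-a)$ & $m$ & $m/\gcd(a,m)$ & if $m=2a$\\ \hline
quadric, $n\ge3$ & $n$ & $n$ & $2$ & yes\\ \hline
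$\LG(m,2m)$ & $m(m+1)/2$ & $m+1$ & $2$ & yes\\ \hline
$\OG(m,2m)$ & $m(m-1)/2$ & $2m-2$ & $2$ ($m$ even), $4$ ($m$ odd) & if $m$ is even\\ \hline
$E_6/P_1$ & $16$ & $12$ & $3$ & no\\ \hline
$E_7/P_7$ & $27$ & $18$ & $2$ & yes\\ \hline
\end{tabular}
\vspace{1mm}
\caption{The irreducible Hermitian symmetric spaces.}
\label{tab : spaces}
\end{table}

For $N=2$, we obtain an algebraic counterpart of Cheng's maximal diameter theorem in Riemannian geometry \cite{Che}.

\begin{theorem}[Theorem~\ref{thm : main}]\label{thm : intro tube}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one.
Then exactly one of the following holds.
\begin{enumerate}
    \item Any two points of $X$ are joined by a chain of rational curves of degree less than $2n$.
    \item $X$ is an irreducible Hermitian symmetric space of tube type.
\end{enumerate}
\end{theorem}

The assumption on the Picard number cannot be dropped: \S\ref{sec : example} contains a non-homogeneous Fano threefold with $d_2(X)=6$.
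We do not classify the extremal manifolds of higher Picard number.

\subsection{Corollaries}

Hwang and Kebekus \cite{HK} proved that a Fano manifold of index greater than $2n/3$ is connected by conics, provided that its Picard group has a very ample generator.
Under the same assumption, Watanabe \cite{Wat} treated index $2n/3$ using the classification of Severi varieties.
The following covers every index and needs no very ampleness.

\begin{corollary}\label{cor : index}
Let $X$ be a Fano manifold of dimension $n$ whose Picard group is generated by the ample class $H$, and write $-K_X=kH$.
Unless $X$ is a Hermitian symmetric space of tube type, any two points are joined by a chain of rational curves of $H$-degree less than $2n/k$.

In particular, if $k\ge 2n/3$ then any two points are joined by a chain of $H$-degree at most two, unless $X$ is $\LG(3,6)$, $\Gr(3,6)$, $\OG(6,12)$ or $E_7/P_7$.
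\end{corollary}

The Campana--Peternell conjecture \cite{CP} predicts that Fano manifolds with nef tangent bundle are homogeneous.
On a Hermitian symmetric space, some quantum power of the point class is a scalar \cite{CMP}.
We prove the conjecture for manifolds of Picard number one with this property.

\begin{corollary}\label{cor : quantum}
Let $X$ be a Fano manifold of Picard number one with nef tangent bundle.
Then $X$ is Hermitian symmetric if and only if $[\pt]^{*N}\in\QQ[q]\cdot 1$ in its small quantum cohomology for some $N\ge 2$.
\end{corollary}

\subsection{Overview of technical results}

The implication from (1) to (2) in Theorem~\ref{thm : intro main} has three steps.
\begin{enumerate}
    \item Equality yields a family of maps $f\colon\PP^1\to X$ through $N$ fixed points with $f^*T_X\cong\cO(N)^{\oplus n}$ (Proposition~\ref{prop : family}).
    \item Unless $X\cong\PP^n$, this family yields vector fields $E_1,\dots,E_N$ with sum zero, where $E_i$ vanishes at $x_i$ with linear part the identity (Proposition~\ref{prop : residues}).
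    \item These vector fields force $H^0(X,T_X)$ to be semisimple and $X$ to be homogeneous (Proposition~\ref{prop : homogeneous}).
\end{enumerate}
Step (2) uses the descent of multivalued vector fields, which is due to Hwang and Mok \cite{HM03, HM04}.
Their results do not cover positive-dimensional linear minimal rational tangents, and we treat the linear case by a separate argument.
Step (3) is close to the theory of Euler-symmetric varieties \cite{FH} and of prolongations \cite{HM05}.
For $N=2$, it also follows from Liu's characterisation of tube type \cite{Liu}.
We give a direct proof for all $N$.

\subsection{Structure of the paper}

We collect the background on combs and minimal rational tangents in \S\ref{sec : curves}.
The degree bound and step (1) occupy \S\ref{sec : bound}, and step (2) occupies \S\ref{sec : fields}.
In \S\ref{sec : symmetric}, we carry out step (3), prove the converse, and deduce the main theorems.
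The two corollaries are proved in \S\ref{sec : corollaries}.

\section{Rational curves on Fano manifolds}
\label{sec : curves}

We use the following standard facts, all of which can be found in \cite[Chapters II, IV, V]{Kol}.
The Fano manifold $X$ is simply connected, and every finite subset of $X$ lies on an irreducible rational curve.
Every rational curve through a very general point is free.
A general deformation of a free curve avoids any given closed subset of codimension two.
Finally, the space of morphisms $\PP^1\to X$ of degree $e$ with prescribed values at $l$ distinct points has dimension at least $e+n-ln$ at each of its points.

\subsection{Combs}

\begin{definition}\label{def : comb}
A \emph{comb} is a genus zero stable map $C\to\PP^1\times X$ of degree one over $\PP^1$.
Exactly one component of $C$ dominates $\PP^1$.
It is the graph of a morphism $f\colon\PP^1\to X$, possibly constant, called the \emph{handle}.
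The union of the components lying over $t\in\PP^1$ is the \emph{tooth at $t$}.
The \emph{degree} of the comb is the degree of the pullback of $-K_X$ to $C$.
\end{definition}

Every non-empty tooth has degree at least one, and deleting a tooth gives another comb.
Let $\bp=(p_1,\dots,p_N)$ consist of distinct points of $\PP^1$ and let $\bx=(x_1,\dots,x_N)\in X^N$.

\begin{definition}
A comb passes \emph{through $(\bp,\bx)$} if its image contains each $(p_i,x_i)$.
We write $d(\bp,\bx)$ for the least degree of such a comb, and call the combs attaining it \emph{minimal}.
We set
\[
d_N(X):=\sup_{\bp,\bx}d(\bp,\bx)
\hspace{7mm}\text{and}\hspace{7mm}
P^\circ:=\PP^1\setminus\{p_1,\dots,p_N\}.
\]
\end{definition}

A minimal comb has no tooth over $P^\circ$.
For $N=2$, the number $d(\bp,\bx)$ is the least degree of a chain of rational curves from $x_1$ to $x_2$, because such a chain can be attached as a tooth to a constant handle.

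\begin{remark}\label{rem : closed}
Combs of bounded degree have a projective coarse moduli space \cite{FP}.
Hence, the condition $d(\bp,\bx)\le e$ is closed in $(\bp,\bx)$.
Moreover, for fixed $(\bp,\bx)$ and $p_0\in P^\circ$, the set
\[
I(p_0):=\{f(p_0) : f\text{ is the handle of a minimal comb through }(\bp,\bx)\}
\]
is closed in $X$.
\end{remark}

\subsection{Tuples of forms}

Fix an embedding $X\subset\PP^r$ with $\cO_X(1)\cong\cO_X(-mK_X)$.
A morphism $\PP^1\to X$ of degree $e$ is given, up to scale, by a tuple of $r+1$ binary forms of degree $me$ without common zero.
The next lemma is the elementary part of Givental's comparison between stable maps and such tuples \cite{Giv}.

\begin{lemma}\label{lem : limit}
Let $(B,0)$ be a smooth pointed curve, and let $h_b$ be a non-zero tuple of forms depending regularly on $b\in B$.
Assume that $h_b$ has no common zero and defines a morphism to $X$ for $b\neq0$.
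Let $\mathcal{S}\to B$ be a family of nodal curves with a map to $\PP^1\times X$ that extends the family of graphs.
Write $f$ for the morphism given by the horizontal component of $\mathcal{S}_0$, and $e_t$ for the total degree of the components of $\mathcal{S}_0$ over $t\in\PP^1$.

Then the greatest common divisor of $h_0$ has divisor $m\sum_t e_t[t]$, and dividing $h_0$ by it gives the tuple of $f$.
\end{lemma}
\begin{proof}
Away from the common zeros of $h_0$, the maps $h_b$ converge to the map defined by $h_0$, which is therefore $f$.
Let $\lambda$ be a general linear form on $\PP^r$.
Its divisor on $\mathcal{S}$ contains no component of $\mathcal{S}_0$ and, near $b=0$, pushes forward to the divisor of $\lambda(h_b)$ on $B\times\PP^1$.
Restricting to $b=0$ gives
\[
\operatorname{div}\lambda(h_0)=f^*\operatorname{div}\lambda+m\sum_t e_t[t].
\]
The first summand moves in a linear system without base points, so the claim follows.
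\end{proof}

\begin{lemma}\label{lem : evaluation}
Let $M$ be an irreducible family of morphisms $f\colon\PP^1\to X$ of degree $d(\bp,\bx)$ with $f(p_i)=x_i$ for all $i$.
Let $W$ be its closure in the projective space of tuples.
Then evaluation extends to a morphism
\[
\ev\colon P^\circ\times W\longrightarrow X,
\]
and $\ev_t\colon W\to X$ is finite for each $t\in P^\circ$.
\end{lemma}
\begin{proof}
Any stable limit of members of $M$ is a minimal comb, so it has no tooth over $P^\circ$.
By Lemma~\ref{lem : limit}, no tuple in $W$ has a common zero in $P^\circ$.
Thus, $\ev$ is a morphism.
The map $\ev_t$ is finite because $\ev_t^*\cO_X(1)\cong\cO_W(1)$ is ample.
\end{proof}

\subsection{Minimal rational tangents}\label{sec : vmrt}

We refer to \cite{Hwa01} for this material.
Fix an irreducible dominating component $\cK$ of the space of rational curves on $X$ of least possible degree, and write this degree as $p+2$.
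For general $x\in X$, let $\cK_x$ be the space of members of $\cK$ with a marked point mapping to $x$.
We need the following results.
\begin{itemize}
    \item[(F1)] $\cK_x$ is smooth and projective of pure dimension $p$.
    Taking the tangent direction at $x$ defines a finite morphism $\tau_x\colon\cK_x\to\PP(T_xX)$ \cite{Keb}.
    It is the normalisation of its image $\cC_x$ \cite{HM04}.
    \item[(F2)] A general member $g\colon\PP^1\to X$ of $\cK$ is \emph{standard}, meaning that
    \[
    g^*T_X\cong\cO(2)\oplus\cO(1)^{\oplus p}\oplus\cO^{\oplus(n-1-p)}.
    \]
    At a standard member of $\cK_x$, the map $\tau_x$ is an immersion.
    The affine tangent space of the corresponding branch of $\cC_x$ is the fibre of the \emph{positive part} $\cO(2)\oplus\cO(1)^{\oplus p}$ at the marked point.
    \item[(F3)] The union of the $\cC_x$ over general $x$ is irreducible.
    In particular, for general $x$, either all components of $\cC_x$ are linear subspaces or none of them is.
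    We call $\cK$ \emph{linear} or \emph{non-linear} accordingly.
    A point counts as a linear subspace.
    \item[(F4)] If $\cK$ is linear, then there are a $\PP^{p+1}$-bundle $\varphi\colon\widetilde X\to S$ over a smooth irreducible variety and an \'etale morphism $\mu\colon\widetilde X\to X$, such that the general members of $\cK$ are images of lines in the fibres of $\varphi$ (\cite[Theorem~3.1]{Ara} and \cite[Proposition~2.1]{Hwa07}).
\end{itemize}

The following consequence of (F1) goes back to \cite{HM04}.

\begin{lemma}\label{lem : cone}
Let $Z$ be a component of $\cC_x$ for general $x$.
If the projective tangent spaces at general points of $Z$ contain a common point $v$, then $Z$ is linear.
\end{lemma}
\begin{proof}
We may assume $p>0$.
Projection from $v$ is not generically finite on $Z$, so $Z$ is a cone with vertex $v$.
Pass to an affine chart with origin $v$.
Scaling lifts to the normalisation of this affine cone, whose coordinate ring is then non-negatively graded with $\CC$ in degree zero.
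By (F1) this ring is regular, so it is a polynomial ring.
Its generators have degree one, because $\CC^\times$ acts freely away from the origin.
Hence, the normalisation map is linear.
\end{proof}

\begin{lemma}\label{lem : foliation}
Let $X$ have Picard number one.
Let $\Omega\subset X$ be a Zariski open set containing the image of a morphism $f\colon\PP^1\to X$ with $f^*T_X$ ample.
Then:
\begin{enumerate}
    \item $\Omega$ is simply connected.
    \item If $F\subset T_\Omega$ is an integrable subbundle to which the general members of $\cK$ are tangent, then $F=T_\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every prime divisor is ample and meets $f(\PP^1)$.
So $X\setminus\Omega$ has codimension at least two, which gives (1).

For (2), extend $\det(T_\Omega/F)$ to a line bundle $L$ on $X$.
A general member of $\cK$ lies in $\Omega$, and the Bott connection gives a holomorphic connection on the pullback of $T_\Omega/F$ to it.
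Thus, $L$ has degree zero on this curve and is numerically trivial.
On the other hand, $f^*(T_\Omega/F)$ is a quotient of an ample bundle, so it has positive degree unless it is zero.
\end{proof}

\section{The degree bound and its equality case}
\label{sec : bound}

In this section, the Picard number of $X$ is arbitrary.

\subsection{Colliding the marked points}

\begin{theorem}\label{thm : bound}
For every $(\bp,\bx)$, we have $d(\bp,\bx)\le Nn$.
If equality holds, then $I(p_0)=X$ for every $p_0\in P^\circ$.
\end{theorem}
\begin{proof}
Write $d=d(\bp,\bx)$ and $I=I(p_0)$, and choose the coordinate on $\PP^1$ so that $p_0=\infty$.
Let $z\in X$ be very general, and choose coordinates on $\PP^r$ with $z=[1:0:\cdots:0]$.

Take a rational curve through $z,x_1,\dots,x_N$ and precompose it with a non-constant rational function having suitable values at $\infty,p_1,\dots,p_N$.
This gives a morphism $\PP^1\to X$ with $\infty\mapsto z$ and $p_i\mapsto x_i$, of some degree $e$.
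Let $M$ be an irreducible component of the space of such morphisms of degree $e$.
Then
\[
\dim M\ge e-Nn.
\]

We regard $M$ as a subset of the affine space $Q$ of tuples of polynomials $(g_0,\dots,g_r)$ with $g_0$ monic of degree $me$ and $\deg g_j<me$ for $j>0$.
The group $\CC^\times$ acts on $Q$ by $(s\cdot g)(t)=s^{me}g(t/s)$.
Let
\[
Y:=\overline{\{(s,s\cdot g) : s\in\CC^\times,\ g\in M\}}\subset\CC\times Q,
\hspace{7mm}
Y_0:=\{h\in Q : (0,h)\in Y\}.
\]
As $s\to0$, the tuple $s\cdot g$ tends to $(t^{me},0,\dots,0)$.
So $Y_0$ is a non-empty divisor in the irreducible variety $Y$, and
\begin{equation}\label{eqn : dim Y0}
\dim Y_0=\dim M\ge e-Nn.
\end{equation}

\textit{Claim: Every $h\in Y_0$ has the form
\begin{equation}\label{eqn : factorisation}
h=t^{me_0}\prod_{j=1}^{l}(t-t_j)^{me_j}\cdot\bar h,
\end{equation}
where $t_j\in\CC^\times$, the integers $e_1,\dots,e_l$ are positive, $e_0\ge d$, and $\bar h\colon\PP^1\to X$ is a morphism with $\bar h(\infty)=z$.
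If $e_0=d$, then $\bar h(0)\in I$.}

\textit{Proof of Claim:}
Write $(0,h)$ as a limit of points $(s_b,s_b\cdot g_b)$ with $s_b\ne 0$ and $g_b\in M$, where $b$ runs over a punctured smooth curve.
After a finite base change, the maps
\[
\PP^1\longrightarrow\PP^1\times\PP^1\times X,
\hspace{7mm}
u\longmapsto(u,s_bu,g_b(u))
\]
have a stable limit $C$.
Write $(u,t)$ for the coordinates on $\PP^1\times\PP^1$.
There, $C$ pushes forward to $\{t=0\}+\{u=\infty\}$.
Hence, one component $C_1$ of $C$ maps isomorphically to $\{t=0\}$, one component $C_2$ maps isomorphically to $\{u=\infty\}$, and all others map to points of $\PP^1\times\PP^1$.

Apply Lemma~\ref{lem : limit} to the tuples $s_b\cdot g_b$ and the coordinate $t$.
Since $h\in Q$, there is no common zero at $\infty$.
We obtain \eqref{eqn : factorisation}, where $\bar h$ is the map on $C_2$ and $e_0$ is the degree of the part of $C$ over $t=0$.

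This part contains $C_1$ and the components over the points $(u,0)$ with $u\neq\infty$.
With respect to the coordinate $u$, these form a comb through $(\bp,\bx)$.
Thus, $e_0\ge d$.
If $e_0=d$, then this comb is minimal, and the components over $(\infty,0)$ are contracted in $X$.
As $C$ is connected, $C_1$ and $C_2$ are joined within the fibre over $(\infty,0)$.
So the value of the handle at $u=\infty$ is $\bar h(0)$, which proves the Claim.

\textit{Conclusion:}
Let $H_{\bar e}$ be the space of morphisms $\bar h\colon\PP^1\to X$ of degree $\bar e$ with $\bar h(\infty)=z$.
By the choice of $z$, each $\bar h^*T_X$ is globally generated.
Hence, $H_{\bar e}$ is smooth of pure dimension $\bar e$ whenever it is non-empty.

Only finitely many sequences $(\bar e,e_0,\dots,e_l)$ occur in \eqref{eqn : factorisation}, since their sum is $e$.
For each of them, the data $(\bar h,t_1,\dots,t_l)$ that define points of $Y_0$ form a constructible subset $D\subset H_{\bar e}\times(\CC^\times)^l$.
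By \eqref{eqn : dim Y0}, one of these sets is non-empty and satisfies
\begin{equation}\label{eqn : count}
e-Nn\le\dim D\le\bar e+l\le e-e_0\le e-d.
\end{equation}
This proves $d\le Nn$.

Now let $d=Nn$, so that \eqref{eqn : count} consists of equalities.
Then $e_0=d$, and the projection of $D$ contains a dense subset of a component $H'$ of $H_{\bar e}$.
Since $I$ is closed, the Claim gives $\bar h(0)\in I$ for all $\bar h\in H'$.
But $H'$ is stable under precomposition with translations.
So $\bar h(t)\in I$ for all $t\in\CC$, and hence $z=\bar h(\infty)\in I$.
The closed set $I$ does not depend on the very general point $z$, so $I=X$.
\end{proof}

\subsection{Extremal families}

\begin{definition}\label{def : extremal}
Let $d(\bp,\bx)=Nn$.
An \emph{extremal family through $(\bp,\bx)$} is a connected component $M$ of the space of morphisms $f\colon\PP^1\to X$ with
\[
f(p_i)=x_i\text{ for all }i
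\hspace{7mm}\text{and}\hspace{7mm}
f^*T_X\cong\cO(N)^{\oplus n}.
\]
\end{definition}

\begin{remark}\label{rem : etale}
For $f\in M$, the bundle $f^*T_X(-p_1-\cdots-p_N)$ is trivial.
So $M$ is smooth of dimension $n$, and its tangent space at $f$ maps isomorphically to each fibre of this bundle.
Therefore, the maps
\[
M\longrightarrow X,\quad f\longmapsto f(t)
\hspace{7mm}\text{and}\hspace{7mm}
M\longrightarrow T_{x_i}X,\quad f\longmapsto f'(p_i)
\]
are \'etale for all $t\in P^\circ$ and all $i$.
Here, derivatives are taken in any local coordinate.
\end{remark}

\begin{proposition}\label{prop : family}
Assume $d_N(X)=Nn$, and let $\Omega\subset X$ be a dense Zariski open set.
Then there is an extremal family through some $(\bp,\bx)$ with $\bx\in\Omega^N$.
\end{proposition}
\begin{proof}
By Remark~\ref{rem : closed}, the equality $d(\bp,\bx)=Nn$ holds on a dense open set.
Choose general points $p_0,\dots,p_N\in\PP^1$.
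For general $(x_0,\dots,x_N)\in X^{N+1}$, no comb of degree less than $Nn$ then passes through any $N$ of the $N+1$ pairs $(p_i,x_i)$.

By Theorem~\ref{thm : bound}, some comb of degree $Nn$ passes through all $N+1$ pairs.
Deleting a tooth would lower its degree and lose at most one pair.
So the comb has no teeth, and evaluation at $p_0,\dots,p_N$ is a dominant map from the space of morphisms of degree $Nn$ to $X^{N+1}$.

Let $f$ be a general point of a reduced component dominating $X^{N+1}$.
Then $f(p_i)\in\Omega$ for all $i$, and generic smoothness shows that
\[
H^0(\PP^1,f^*T_X)\longrightarrow\bigoplus_{i=0}^NT_{f(p_i)}X
\]
is surjective.
Thus, each of the $n$ line bundle summands of $f^*T_X$ has degree at least $N$.
Their degrees add up to $Nn$, so $f^*T_X\cong\cO(N)^{\oplus n}$.
\end{proof}

\section{Vector fields from extremal families}
\label{sec : fields}

Throughout this section, $X$ has Picard number one.
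Let $M$ be an extremal family and let $W$ be its closure as in Lemma~\ref{lem : evaluation}.
For $t\in P^\circ$, the map $\ev_t\colon W\to X$ is finite and surjective.
Differentiating $\ev$ along $P^\circ$ gives the \emph{velocity}
\begin{equation}\label{eqn : velocity}
V_t\in H^0(W,\ev_t^*T_X),
\hspace{7mm}
V_t(f)=f'(t)\text{ for }f\in M,
\end{equation}
which we think of as a multivalued vector field on $X$.

\subsection{The non-linear case}

The following result is due to Hwang and Mok (see \cite{HM04} and the discussion in \cite{Hwa07}).
We include a proof of the form that we need.

\begin{proposition}\label{prop : descent}
Assume that $\cK$ is non-linear, and let $\phi\colon W\to X$ be a finite surjective morphism from an irreducible variety.
Then every $V\in H^0(W,\phi^*T_X)$ is the pullback of a vector field on $X$.
\end{proposition}
\begin{proof}
We may replace $W$ by a finite cover and assume that $W$ is normal and $\phi$ is Galois.
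Since $X$ is smooth and simply connected, purity of the branch locus shows that the Galois group is generated by elements that fix a divisor pointwise.
Let $\sigma$ be such an element, with fixed divisor $R$.
The section $\Delta:=\sigma^*V-V$ vanishes on $R$, and it suffices to prove $\Delta=0$.

Let $U\to\cK^\circ$ be the universal $\PP^1$-bundle over the standard members of $\cK$.
The evaluation map $U\to X$ is smooth, so $U_W:=U\times_XW$ is normal of pure dimension $\dim U$.
Let
\[
U_W\longrightarrow\cK'\longrightarrow\cK^\circ
\]
be the Stein factorisation.
The divisor $\phi(R)$ is ample, so the preimage of $R$ in $U_W$ surjects onto $\cK^\circ$.
Its image in $\cK'$ therefore contains a connected component of $\cK'$.
Let $U'\subset U_W$ be the preimage of that component.

Consider the quotient of the pullback of $T_X$ to $U'$ by the positive part.
It is trivial on each fibre of $U'\to\cK'$.
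These fibres are connected and projective, and each contains a zero of $\Delta$.
Hence, $\Delta$ lies in the positive part everywhere on $U'$.

The map $U'\to W$ is smooth, hence dominant.
Its fibre over a general $w\in W$ is a non-empty open subset of $\cK_{\phi(w)}$.
By (F2), the vector $\Delta(w)$ lies in the affine tangent spaces at general points of a component of $\cC_{\phi(w)}$.
This component is not linear, so $\Delta(w)=0$ by Lemma~\ref{lem : cone}.
\end{proof}

\subsection{The linear case}

In this case, the spaces $\PP^{p+1}$ of (F4) form a web.
We use its discriminant, as is done in \cite{HM03}.
The point here is that the curves of an extremal family cannot meet it.

\begin{proposition}\label{prop : linear}
If $\cK$ is linear and $d_N(X)=Nn$ for some $N\ge2$, then $X\cong\PP^n$.
\end{proposition}
\begin{proof}
Let $\varphi$ and $\mu$ be as in (F4).
The tangent spaces of the fibres of $\varphi$ define a map $\widetilde X\to\Gr(p+1,T_X)$.
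Let $\cW$ be the closure of its image, which is irreducible of dimension $n$.
Let $\Omega\subset X$ be the largest open set over which $\cW\to X$ is \'etale.
By Proposition~\ref{prop : family}, there is an extremal family $M$ through some $(\bp,\bx)$ with $\bx\in\Omega^N$.

\textit{Claim 1: Let $t\in P^\circ$, and let $B\subset M$ be an analytic open set on which $\ev_t$ is injective.
Then the local flow of the vector field $V_t\circ(\ev_t|_B)^{-1}$ on $\ev_t(B)$ preserves $\cW$.}

\textit{Proof of Claim 1:}
Let $F$ be a fibre of $\varphi$, and form $W\times_XF$ using $\ev_t$ and $\mu$.
The map
\[
W\times_XF\longrightarrow T_{\varphi(F)}S,
\hspace{7mm}
(w,y)\longmapsto d\varphi\big((d\mu_y)^{-1}V_t(w)\big)
\]
is a morphism from a projective scheme to a vector space, so it is locally constant.
Thus, for each local inverse of $\mu$, our vector field is projectable along $\varphi\circ\mu^{-1}$, and its flow preserves the associated foliation.
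Over a dense open subset of $X$, the variety $\cW$ consists of the tangent spaces of these foliations.
Hence, the natural lift of the vector field to $\Gr(p+1,T_X)$ is tangent to $\cW$ on a dense subset.
It therefore preserves the ideal of $\cW$, proving Claim 1.

\textit{Claim 2: Every $f\in M$ has image in $\Omega$.}

\textit{Proof of Claim 2:}
We have $f(p_i)\in\Omega$ for all $i$, and hence $f(t_0)\in\Omega$ for some $t_0\in P^\circ$.
Given $t_1\in P^\circ$, choose a path from $t_0$ to $t_1$ in $P^\circ$.
By Remark~\ref{rem : etale}, there is a neighbourhood $B$ of $f$ on which $\ev_t$ is an open embedding for every $t$ on the path.
The maps $\ev_t\circ(\ev_{t_0}|_B)^{-1}$ form the flow of the time-dependent vector field of Claim 1.
So we obtain an isomorphism of germs
\[
(X,f(t_0))\cong(X,f(t_1))
\]
preserving $\cW$.
As $\cW$ is \'etale over $f(t_0)$, it is \'etale over $f(t_1)$.
This proves Claim 2.

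\textit{Conclusion:}
By Lemma~\ref{lem : foliation}(1), the irreducible finite \'etale cover $\cW|_\Omega\to\Omega$ has degree one.
It thus defines an integrable subbundle of $T_\Omega$ of rank $p+1$, to which the general members of $\cK$ are tangent.
Lemma~\ref{lem : foliation}(2) gives $p+1=n$.
Then $\mu\colon\PP^n\to X$ is a finite \'etale cover, and hence an isomorphism.
\end{proof}

\subsection{Residues}

\begin{definition}
A vector field on $X$ is an \emph{Euler field at $x$} if it vanishes at $x$ and its linear part at $x$ is the identity.
\end{definition}

\begin{proposition}\label{prop : residues}
Assume that $\cK$ is non-linear, and let $M$ be an extremal family through $(\bp,\bx)$.
Write $G=\mathrm{Aut}^\circ(X)$ and $\fg=H^0(X,T_X)$.
\begin{enumerate}
    \item For each $f\in M$, the set $f(P^\circ)$ lies in a single $G$-orbit.
    \item There are Euler fields $E_i\in\fg$ at $x_i$ with $E_1+\cdots+E_N=0$.
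\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition~\ref{prop : descent}, we may regard each velocity \eqref{eqn : velocity} as an element of $\fg$.
Then
\begin{equation}\label{eqn : ode}
f'(t)=V_t(f(t))\hspace{7mm}\text{for all }f\in M,\ t\in P^\circ.
\end{equation}
For fixed $t$, the map $\ev_t\colon M\to X$ is dominant, so an element of $\fg$ is determined by its values at finitely many points $f_1(t),\dots,f_l(t)$ with $f_j\in M$.
Solving \eqref{eqn : ode} for these $f_j$ by Cramer's rule shows that $V_t\,dt$ is a regular algebraic $\fg$-valued $1$-form on $P^\circ$.
Integrating it locally in $G$ gives (1).

Let $E_i$ be the residue of $V_t\,dt$ at $p_i$.
The residue theorem gives $\sum_iE_i=0$, so it remains to compute $E_i$ near $x_i$.
Choose a coordinate $t$ centred at $p_i$ and coordinates $y$ on $X$ centred at $x_i$.
Expand
\[
V_t(y)=\sum_{j\ge j_0}\sum_{k\ge0}t^jV_{j,k}(y),
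\]
where $V_{j,k}$ is homogeneous of degree $k$.
Let $\nu$ be the least value of $j+k$ with $V_{j,k}\neq0$.
Writing $f(t)=tu+O(t^2)$ turns \eqref{eqn : ode} into
\[
u+O(t)=t^\nu\sum_{j+k=\nu}V_{j,k}(u)+O(t^{\nu+1}).
\]
The sum is a non-zero polynomial in $u$, as its terms have distinct degrees.
By Remark~\ref{rem : etale}, the vector $u$ ranges over a dense subset of $\CC^n$.
Hence, $\nu=0$ and the sum equals $u$.
In particular, $V_{-1,0}=0$ and $V_{-1,1}(u)=u$, so $E_i$ is an Euler field at $x_i$.
\end{proof}

\section{Hermitian symmetric spaces}
\label{sec : symmetric}

\subsection{From Euler fields to homogeneity}

\begin{proposition}\label{prop : homogeneous}
Let $X$ have Picard number one.
If $\cK$ is non-linear and $d_N(X)=Nn$ for some $N\ge2$, then $X$ is an irreducible Hermitian symmetric space.
\end{proposition}
\begin{proof}
Since $X$ is Fano, $G=\mathrm{Aut}^\circ(X)$ is a linear algebraic group.
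Its Lie algebra is $\fg$.

\textit{Claim 1: $G$ has an open orbit $\Omega$, and Lemma~\ref{lem : foliation} applies to it.}

\textit{Proof of Claim 1:}
Let $\psi$ be a $G$-invariant rational function.
By Propositions~\ref{prop : family} and \ref{prop : residues}, there is an Euler field at some point where $\psi$ is regular.
This field annihilates $\psi$, but it multiplies the lowest non-constant Taylor term of $\psi$ by its degree.
So $\psi$ is constant, and Rosenlicht's theorem gives an open orbit $\Omega$.
Now choose an extremal family with $\bx\in\Omega^N$.
Its curves lie in $\Omega$ by Proposition~\ref{prop : residues}(1), proving Claim 1.

We keep this family and its Euler fields $E_1,\dots,E_N$, and put $x=x_1$ and $L=T_xX$.
The semisimple part $E$ of $E_1$ lies in the Lie algebra of the stabiliser $G_x$ and is again an Euler field at $x$.
The torus generated by $E$ acts faithfully on $L$, so it is a copy of $\CC^\times$ acting by scalars.
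By \cite{BB}, an invariant open neighbourhood of $x$ is equivariantly isomorphic to $L$.
In this chart,
\[
\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\cdots,
\]
where the eigenspace $\fg_j$ of $\operatorname{ad}E$ consists of the vector fields in $\fg$ that are homogeneous polynomials of degree $j+1$.
As the orbit of $x$ is open, $\fg_{-1}$ is the space $L$ of all constant vector fields.
The family $\cK$ is $G$-invariant, so the results of \S\ref{sec : vmrt} hold at every point of $\Omega$.

\textit{Claim 2: $\cC_x$ is smooth and irreducible, and it spans $\PP(L)$.}

\textit{Proof of Claim 2:}
The group $\CC^\times$ acts trivially on $\PP(L)$, and hence on $\cK_x$ by finiteness of $\tau_x$.
So every member of $\cK_x$ is an invariant curve, given in the chart by $t\mapsto t\alpha$ for some $\alpha\in L$.
In particular, $\tau_x$ is injective.

A first-order deformation $t^jv$ of this map, with $v\in L$, has weight $1-j$.
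Since the action on $\cK_x$ is trivial, each tangent vector to $\cK_x$ is represented by a deformation $tv$.
Its image under $d\tau_x$ is $v$ modulo $\alpha$, while $t\alpha$ is a reparametrisation.
Hence, $\tau_x$ is an embedding and $\cC_x$ is smooth.

As $\Omega=G/G_x$ is simply connected, $G_x$ is connected and preserves each component of $\cC_x$.
The components of $\cC_x$ therefore correspond to those of $G\times_{G_x}\cC_x$, which is irreducible by (F3).

Finally, the linear spans of the $\cC_{x'}$ for $x'\in\Omega$ form a $G$-invariant subbundle of $T_\Omega$.
It is invariant under the translations $\fg_{-1}$, so it is constant in the chart and hence integrable.
By Lemma~\ref{lem : foliation}(2), it equals $T_\Omega$.
This proves Claim 2.

\textit{Claim 3: Every non-zero ideal $\fa\subset\fg$ has $\fa_1\ne0$, where $\fa_j:=\fa\cap\fg_j$.}

\textit{Proof of Claim 3:}
Filter $\fa$ by the order of vanishing at $x_i$.
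The operator $\operatorname{ad}E_i$ preserves this filtration and acts by $j$ on the graded piece of order $j+1$.
That piece has dimension $\dim\fa_j$, because $\fa$ is $G$-stable and $x_i\in G\cdot x$.
Therefore,
\begin{equation}\label{eqn : trace}
0=\operatorname{tr}\big(\operatorname{ad}(E_1+\cdots+E_N)|_\fa\big)=N\sum_{j\ge-1}j\dim\fa_j.
\end{equation}
Bracketing with constant vector fields shows that $\fa_j\neq0$ implies $\fa_{j-1}\ne0$ whenever $j\ge0$.
So $\fa_{-1}\neq0$, and \eqref{eqn : trace} forces $\fa_j\ne0$ for some $j>0$.
Claim 3 follows.

\textit{Claim 4: $\fg$ is semisimple.}

\textit{Proof of Claim 4:}
Assume for contradiction that $\fa$ is a non-zero abelian ideal.
By Claim 3, it contains a vector field $y\mapsto A(y,y)$, where $A\colon L\times L\to L$ is symmetric, bilinear and non-zero.
Bracketing with constant vector fields gives
\[
A_v:=A(v,\cdot)\in\fa_0
\hspace{7mm}\text{and}\hspace{7mm}
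A(v,w)\in\fa_{-1}
\]
for all $v,w\in L$.
Since $\fa$ is abelian, we obtain
\begin{equation}\label{eqn : square zero}
A(A(L,L),L)=0.
\end{equation}
In particular, $A_v^2=0$.

Let $Z\subset L$ be the affine cone over $\cC_x$.
The flow of $A$ fixes $x$ with identity differential, so it preserves every member of $\cK_x\cong\cC_x$.
Hence, each non-zero $\alpha\in Z$ is an eigenvector of the nilpotent operator $A_\alpha$, and so
\begin{equation}\label{eqn : quadrics}
A(\alpha,\alpha)=0\hspace{7mm}\text{for all }\alpha\in Z.
\end{equation}

Since $Z$ spans $L$, there are $\alpha,\beta\in Z$ with $\gamma:=A(\alpha,\beta)\neq0$.
The flows of $A_\beta$ and $A_\alpha$ preserve $Z$, so $\alpha+s\gamma$ and $\beta+s\gamma$ lie in $Z$ for all $s\in\CC$.
The closed cone $Z$ thus contains the linear spans $\langle\alpha,\gamma\rangle$ and $\langle\beta,\gamma\rangle$.
In particular,
\[
\gamma\in Z
\hspace{7mm}\text{and}\hspace{7mm}
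\alpha,\beta\in T_\gamma Z.
\]
By Claim 2, the cone $Z$ is smooth at $\gamma$.
So every $\eta\in T_\gamma Z$ is the velocity of an arc $y(s)=\gamma+s\eta+O(s^2)$ in $Z$.
Equations \eqref{eqn : quadrics} and \eqref{eqn : square zero} give
\[
0=A(y(s),y(s))=A(y(s)-\gamma,y(s)-\gamma)=s^2A(\eta,\eta)+O(s^3).
\]
By polarisation, $A$ vanishes on $T_\gamma Z\times T_\gamma Z$.
This contradicts $A(\alpha,\beta)\ne0$ and proves Claim 4.

\textit{Conclusion:}
The Killing form pairs $\fg_j$ perfectly with $\fg_{-j}$, so $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$.
The Lie algebra $\fg_0\oplus\fg_1$ of $G_x$ is then parabolic with abelian nilradical.
Hence, $\Omega$ is projective and $X=G/G_x$.
The group $G$ is simple because it acts faithfully and $X$ has Picard number one.
\end{proof}

\subsection{The converse}

Let $X=G/P$ be an irreducible Hermitian symmetric space with $G=\mathrm{Aut}^\circ(X)$, and let $T\subset G$ be a maximal torus.
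For each $v\in X^T$, there is a unique cocharacter $\xi_v$ of $T$ that acts on $T_vX$ with all weights equal to one.
It pairs to $0$ or $\pm1$ with every root.
The $\xi_v$ form one orbit of the Weyl group, and $X$ is of tube type precisely when this orbit is stable under $-1$.

\begin{proposition}\label{prop : converse}
If $x_1,\dots,x_N\in X^T$ satisfy $\xi_{x_1}+\cdots+\xi_{x_N}=0$, then $d_N(X)=Nn$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm : bound}, it suffices to prove $d(\bp,\bx)\ge Nn$ for some $\bp$.
For $v\in X^T$, let $\kappa(v)$ be the sum of the weights of $T_vX$.
An irreducible $T$-invariant curve $C$ joins two fixed points $v$ and $w$, and its tangent weight $\alpha$ at $v$ is a root.
Comparing the weights of $-K_X$ at the two ends gives $\kappa(v)-\kappa(w)=(-K_X\cdot C)\,\alpha$, and hence
\begin{equation}\label{eqn : edge}
-K_X\cdot C\ge\langle\xi_{x_i},\kappa(v)-\kappa(w)\rangle
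\hspace{7mm}\text{for all }i.
\end{equation}

By Borel's fixed point theorem, some minimal comb through $(\bp,\bx)$ is fixed by $T$, where $T$ acts trivially on $\PP^1$.
Its handle takes values in $X^T$, so it is constant with some value $v$.
Its tooth at $p_i$ joins $x_i$ to $v$ by invariant curves.
Summing \eqref{eqn : edge} along these chains yields
\[
d(\bp,\bx)\ge\sum_{i=1}^N\langle\xi_{x_i},\kappa(x_i)-\kappa(v)\rangle
=Nn-\Big\langle\sum_{i=1}^N\xi_{x_i},\kappa(v)\Big\rangle=Nn.
\qedhere
\]
\end{proof}

\begin{remark}
This gives the values of $N$ in Table~\ref{tab : spaces}.
For tube type, use a pair $\pm\xi_v$.
For $\Gr(a,m)$, use $m/\gcd(a,m)$ consecutive cyclic intervals of length $a$ in $\{1,\dots,m\}$.
For $\OG(m,2m)$ with $m$ odd, extend the sign vectors $({+}{+}{+})$ and $({+}{-}{-})$ by plus signs, and $({-}{+}{-})$ and $({-}{-}{+})$ by minus signs.
For $E_6/P_1$, use the three weights in a monomial of the invariant cubic form.
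\end{remark}

\subsection{Proof of the main theorems}

\begin{theorem}\label{thm : main}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one.
\begin{enumerate}
    \item $d_N(X)=Nn$ for some $N\ge2$ if and only if $X$ is an irreducible Hermitian symmetric space.
    \item $d_2(X)=2n$ if and only if $X$ is an irreducible Hermitian symmetric space of tube type.
\end{enumerate}
\end{theorem}
\begin{proof}
If $d_N(X)=Nn$, then $X$ is Hermitian symmetric by Proposition~\ref{prop : linear} or Proposition~\ref{prop : homogeneous}.
Conversely, let $X$ be Hermitian symmetric.
The sum of all the $\xi_v$ is invariant under the Weyl group and hence zero.
So Proposition~\ref{prop : converse} applies with $N=|X^T|$, which proves (1).
For tube type, it also applies with $N=2$.

It remains to show that $d_2(X)=2n$ implies tube type.
If $\cK$ is linear, then $X\cong\PP^n$ and $2n=d_2(X)=n+1$, so $X\cong\PP^1=\Gr(1,2)$.
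Otherwise, Proposition~\ref{prop : residues} gives a vector field $E_1$ that is an Euler field at $x_1$, while $-E_1$ is an Euler field at $x_2$.
The same holds for its semisimple part $E$.
Let $T$ be a maximal torus whose Lie algebra contains $E$.
It fixes the isolated zeros $x_1,x_2$ of $E$, and we have $\xi_{x_2}=-\xi_{x_1}$.
Thus, $X$ is of tube type.
\end{proof}

Together with Theorem~\ref{thm : bound}, this proves Theorems~\ref{thm : intro main} and \ref{thm : intro tube}.

\subsection{An example of higher Picard number}\label{sec : example}

Let $X$ be the blowup at the vertex of the cone in $\PP^4$ over $\PP^1\times\PP^1$.
Let $H$ be the pullback of the hyperplane class, and let $F_1,F_2$ be the fibre classes of the two maps $X\to\PP^1$.
These three classes are nef, and
\[
-K_X=2H+F_1+F_2
\]
is ample.
Two general points of the cone do not lie on a line contained in it.
So every chain joining two general points of $X$ has $H$-degree at least two and $F_i$-degree at least one for $i=1,2$.
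Hence, $d_2(X)=6=2n$.
However, $X$ is not homogeneous, since $\mathrm{Aut}^\circ(X)$ preserves the exceptional divisor.

\section{Large index and quantum cohomology}
\label{sec : corollaries}

\begin{proof}[Proof of Corollary~\ref{cor : index}]
The first statement is Theorem~\ref{thm : intro tube} divided by $k$.
For a space of tube type, $2n/k$ is an integer by Table~\ref{tab : spaces}, and it bounds the required $H$-degree by Theorem~\ref{thm : bound}.
So the only exceptions to the second statement are the spaces of tube type with $2n/k=3$.
These are the four spaces listed.
\end{proof}

We write the small quantum product of $X$ with a single variable $q$ that records the anticanonical degree.

\begin{proof}[Proof of Corollary~\ref{cor : quantum}]
As $T_X$ is nef, $X$ is convex.
So the stack $\cM_{0,N+1}(X,e)$ of stable maps of degree $e$ is smooth of the expected dimension, and its boundary is a divisor \cite{FP}.
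Let $F_e$ be a general fibre of
\[
\cM_{0,N+1}(X,e)\longrightarrow\cM_{0,N+1}\times X^N,
\]
lying over $(p_0,\dots,p_N)$ and $(x_1,\dots,x_N)$.
The maps with irreducible domain are dense in $F_e$.
By the splitting axiom, the coefficient of $q^e$ in $[\pt]^{*N}$ is
\[
(\ev_{p_0})_*[F_e]\in H^{2(Nn-e)}(X;\QQ).
\]
The fibre $F_e$ is empty for $e<d_N(X)$ and non-empty for $e=d_N(X)$.
In the latter case, $\ev_{p_0}$ is generically finite on each component by Lemma~\ref{lem : evaluation}, so the coefficient is a non-zero effective class.
Thus, $d_N(X)$ is the least exponent of $q$ in $[\pt]^{*N}$.
It follows that $[\pt]^{*N}\in\QQ[q]\cdot1$ if and only if $d_N(X)=Nn$, and Theorem~\ref{thm : main} finishes the proof.
\end{proof}

\begin{thebibliography}{CMSB02}

\bibitem[Ara06]{Ara}
C.~Araujo, \emph{Rational curves of minimal degree and characterizations of projective spaces}, Math. Ann. \textbf{335} (2006), 937--951.

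\bibitem[BB73]{BB}
A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. (2) \textbf{98} (1973), 480--497.

\bibitem[Cam92]{Cam}
F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 539--545.

\bibitem[CP91]{CP}
F.~Campana and T.~Peternell, \emph{Projective manifolds whose tangent bundles are numerically effective}, Math. Ann. \textbf{289} (1991), 169--187.

\bibitem[CMP09]{CMP}
P.-E. Chaput, L.~Manivel, and N.~Perrin, \emph{Affine symmetries of the equivariant quantum cohomology ring of rational homogeneous spaces}, Math. Res. Lett. \textbf{16} (2009), 7--21.

\bibitem[Che75]{Che}
S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. \textbf{143} (1975), 289--297.

\bibitem[CMSB02]{CMSB}
K.~Cho, Y.~Miyaoka, and N.~I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math., vol.~35, Math. Soc. Japan, 2002, pp.~1--88.

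\bibitem[DH17]{DH}
T.~Dedieu and A.~H\"oring, \emph{Numerical characterisation of quadrics}, Algebr. Geom. \textbf{4} (2017), 120--135.

\bibitem[FH20]{FH}
B.~Fu and J.-M. Hwang, \emph{Euler-symmetric projective varieties}, Algebr. Geom. \textbf{7} (2020), 377--389.

\bibitem[FP97]{FP}
W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math., vol.~62, Part 2, Amer. Math. Soc., 1997, pp.~45--96.

\bibitem[Giv96]{Giv}
A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), no.~13, 613--663.

\bibitem[HH08]{HH}
J.~Hong and J.-M. Hwang, \emph{Characterization of the rational homogeneous space associated to a long simple root by its variety of minimal rational tangents}, Adv. Stud. Pure Math., vol.~50, Math. Soc. Japan, 2008, pp.~217--236.

\bibitem[Hwa01]{Hwa01}
J.-M. Hwang, \emph{Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes, vol.~6, 2001, pp.~335--393.

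\bibitem[Hwa07]{Hwa07}
J.-M. Hwang, \emph{Deformation of holomorphic maps onto Fano manifolds of second and fourth Betti numbers 1}, Ann. Inst. Fourier (Grenoble) \textbf{57} (2007), 815--823.

\bibitem[HK05]{HK}
J.-M. Hwang and S.~Kebekus, \emph{Geometry of chains of minimal rational curves}, J. Reine Angew. Math. \textbf{584} (2005), 173--194.

\bibitem[HM03]{HM03}
J.-M. Hwang and N.~Mok, \emph{Finite morphisms onto Fano manifolds of Picard number 1 which have rational curves with trivial normal bundles}, J. Algebraic Geom. \textbf{12} (2003), 627--651.

\bibitem[HM04]{HM04}
J.-M. Hwang and N.~Mok, \emph{Birationality of the tangent map for minimal rational curves}, Asian J. Math. \textbf{8} (2004), 51--63.

\bibitem[HM05]{HM05}
J.-M. Hwang and N.~Mok, \emph{Prolongations of infinitesimal linear automorphisms of projective varieties and rigidity of rational homogeneous spaces of Picard number 1 under K\"ahler deformation}, Invent. Math. \textbf{160} (2005), 591--645.

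\bibitem[Keb02]{Keb}
S.~Kebekus, \emph{Families of singular rational curves}, J. Algebraic Geom. \textbf{11} (2002), 245--256.

\bibitem[Kol96]{Kol}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3), vol.~32, Springer, 1996.

\bibitem[KMM92]{KMM}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem[Liu23]{Liu}
Y.~Liu, \emph{A characterization of irreducible Hermitian symmetric spaces of tube type by $\CC^*$-actions}, preprint, 2023.

\bibitem[Miy04]{Miy}
Y.~Miyaoka, \emph{Numerical characterisations of hyperquadrics}, Adv. Stud. Pure Math., vol.~42, Math. Soc. Japan, 2004, pp.~209--235.

\bibitem[Mok08]{Mok}
N.~Mok, \emph{Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents}, AMS/IP Stud. Adv. Math., vol.~42, Amer. Math. Soc., 2008, pp.~41--61.

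\bibitem[Nad91]{Nad}
A.~M. Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. \textbf{4} (1991), 681--692.

\bibitem[Wat11]{Wat}
K.~Watanabe, \emph{Lengths of chains of minimal rational curves on Fano manifolds}, J. Algebra \textbf{325} (2011), 163--176.

\end{thebibliography}

\end{document}
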